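\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\n}[2]{\| #1 \|_{#2}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}{{\mathbb R}}
\newcommand{\bt}{{\mathbb T}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\cb}{\mathcal B}
\newcommand{\cd}{\mathcal D}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\title[Small-time global stabilization]{Global stabilization of dispersion-generalized Benjamin-Ono in arbitrarily small time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider dispersion-generalized Benjamin-Ono equations on the circle, with a volume-preserving force confined to an arbitrarily short interval. For every dispersion exponent $0<\al<2$ and every smooth flux, we construct a continuous time-periodic feedback under which the Cauchy problem is globally well-posed, the origin is stable, and solutions of every size vanish identically after a prescribed, arbitrarily short time. No global theory for the unforced equation is needed. The main tool is a triangular change of unknown which turns the nonlocal part of the dispersion into an actuator. The same idea shows that the Whitham and Burgers-Hilbert equations are globally exactly controllable in any positive time.
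\end{abstract}
\maketitle

\section{Introduction}
The subject of this article is the forced dispersion-generalized Benjamin-Ono (DGBO) equation
\begin{equation}\label{eq:dg}
\p_t u + D^\al \p_x u + \p_x F(u) = h, \qquad x\in\bt=\br/2\pi\bz ,
\end{equation}
where $D=|\p_x|$ and $F\in C^\infty(\br)$ satisfies $F(0)=F'(0)=0$. When $F(u)=u^2/2$, the exponents $\al=1$ and $\al=2$ give the Benjamin-Ono and Korteweg-de Vries (KdV) equations. The force $h$ must be supported in a given open interval $\om\subset\bt$. It must also have mean zero, so that volume is conserved. We write $H^s_0$ for the real mean-zero functions in $H^s(\bt)$, with norm $\n{\cdot}{s}$.

For the unforced quadratic equation on $\bt$ with $1<\al<2$, low-regularity and global results were obtained by Molinet and Vento \cite{MV} and Schippa \cite{Sch}. With weaker dispersion or a stronger nonlinearity, global existence cannot be expected in general. On the line, the modified Benjamin-Ono equation has blow-up solutions \cite{MP}, computations indicate blow-up for the quadratic equation when $\al\le\frac12$ \cite{KS}, and waves break in the Whitham equation \cite{Hur}. In such regimes a feedback has to prevent singularities as well as produce decay.

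Control of periodic KdV by a localized force goes back to Russell and Zhang \cite{RZ}. Laurent, Rosier and Zhang \cite{LRZ} stabilized data of any size, and reached arbitrary exponential rates with a time-periodic feedback. Large-data stabilization of Benjamin-Ono is due to Linares and Rosier \cite{LR} and Laurent, Linares and Rosier \cite{LLR}. In these results, the time needed to reach a neighborhood of the origin depends on the data and cannot be prescribed. Related work includes \cite{VP} on generalized Benjamin equations, \cite{CXZZ} on local stabilization along KdV trajectories, and \cite{Zhao} on approximate controllability of Benjamin-Ono.

Our starting point is the article of Flores, Oh and Smith \cite{FOS}. For $F(u)$ quadratic, $1<\al\le2$ and $2-\al<\beta<\al$, they use the feedback $h=-GD^\beta Gu$, where
\begin{equation}\label{eq:G}
Gu=g\Big(u-\int_\bt gu\Big),\qquad 0\le g\in C_c^\infty(\om),\qquad \int_\bt g=1 .
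\end{equation}
They prove global well-posedness in $L^2$ and exponential decay for small data, and they point to the removal of the smallness condition as the remaining issue.

The strongest form of the question is \emph{small-time global stabilization}: can a single feedback bring every state to rest within a prescribed time? Local results of this type are known, for instance for KdV on an interval \cite{Xiang}. Coron and Xiang \cite{CX} obtained a global one for the viscous Burgers equation, with three controls, one of which acts on the whole domain. We know of no global result of this type for a nonlinear dispersive equation with localized control. We prove one for all $0<\al<2$.

Below, \emph{globally well-posed} means that each $u(t_0)\in H^s_0$ gives a unique solution in $C([t_0,\infty);H^s_0)$, which depends continuously on $u(t_0)$, locally uniformly in time. Our first feedback is independent of time.

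\begin{theorem}\label{th:static}
Let $0<\al<2$, let $s\ge4$ be an integer, and let $\la>0$. There is a smooth map $h:H^s_0\to H^{s-2}_0$, with $h(0)=0$ and $\supp h(u)\subset\om$, such that \eqref{eq:dg} with $h=h(u)$ is globally well-posed in $H^s_0$. The solution with $u(0)=u_0$ satisfies
\begin{align}
\n{u(t)}{s}&\le \mathcal K(\n{u_0}{s})\,e^{-\la t}\n{u_0}{s} &&\text{for } t\ge0,\label{eq:dec1}\\
\n{u(t)}{s}&\le C e^{-\la t}\min(1,\n{u_0}{s}) &&\text{for } t\ge1,\label{eq:dec2}
\end{align}
where $\mathcal K$ is nondecreasing and $C$ does not depend on $u_0$.
\end{theorem}

The main result is the following.

\begin{theorem}\label{th:main}
Let $0<\al<2$, let $s\ge4$ be an integer, and let $T>0$. There is a continuous map $h:\br\times H^s_0\to H^{s-2}_0$, $T$-periodic in $t$, with $h(t,0)=0$ and $\supp h(t,u)\subset\om$, for which \eqref{eq:dg} with $h=h(t,u)$ has the following properties.
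\begin{enumerate}
\item It is globally well-posed in $H^s_0$, from any initial time $t_0$.
\item Every solution vanishes identically for $t\ge t_0+2T$.
\item For each $\ve>0$ there is $\delta>0$, independent of $t_0$, such that $\n{u(t_0)}{s}\le\delta$ implies $\n{u(t)}{s}\le\ve$ for all $t\ge t_0$.
\end{enumerate}
\end{theorem}

\textit{Remark:} There is no growth or sign condition on $F$. The lower bound on $\al$ is needed. At $\al=0$ the quadratic equation is a Burgers equation, and a steep negative slope away from $\overline\om$ blows up before its characteristic reaches $\om$, whatever the force. Our proof uses nonlocality and does not cover KdV. Unlike \cite{FOS}, we work with classical solutions rather than in $L^2$, and the feedback is nonlinear with large gains.

Exact controllability persists for dispersion of negative order. Consider
\begin{equation}\label{eq:wh}
\p_t u+m(D)\p_xu+u\p_xu=h,\qquad m(k)=\int_0^\infty\frac{\nu(t)}{t^2+k^2}\,dt\quad(k\neq0),
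\end{equation}
where $\nu\ge0$ and $0<\int_0^\infty \nu(t)(1+t^2)^{-1}dt<\infty$. A constant multiple of $\nu=t^{1+\al}$ gives $m(D)=D^\al$ for $-2<\al<0$, including the Burgers-Hilbert equation $\al=-1$. The Whitham symbol $m(k)=\sqrt{\tanh(k)/k}$ corresponds to $\nu(t)=\frac2\pi\sqrt{t|\tan t|}\,\mathbf 1_{\{\tan t<0\}}$; see \cite[Section 2]{EW}.

\begin{theorem}\label{th:control}
Let $T>0$, let $s$ be an integer, and let $u_0,u_1\in H^s_0$. In each case below there is a force $h$ supported in $\om$ and a solution $u\in C([0,T];H^s_0)$ with $u(0)=u_0$ and $u(T)=u_1$:
\begin{enumerate}
\item for \eqref{eq:dg} with $0<\al<2$ and $s\ge4$, with $h\in C([0,T];H^{s-2}_0)$;
\item for \eqref{eq:wh} with $s\ge2$, with $h\in C([0,T];H^{s-1}_0)$.
\end{enumerate}
\end{theorem}

\textit{Remark:} For \eqref{eq:wh} the group velocity tends to zero at high frequency. The proof is therefore nonlinear even for small data.

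The mechanism is as follows. Since we act on $\om$, we may add to the solution any smooth mean-zero function $\phi$ supported there. All the new nonlinear terms are supported in $\om$ and can be absorbed by the force. The term $D^\al\p_x\phi$ remains, and it is felt on the whole circle. By unique continuation it can damp any finite number of modes as strongly as we wish. High frequencies are damped by the operator of \cite{FOS} with $\beta=\al$. We let $\phi$ depend only on the solution away from the support of $\phi$. The change of unknown is then explicitly invertible, however large the gain, and so it defines a true state feedback.

Several ingredients are borrowed. Approximation by nonlocal tails comes from \cite{DSV,GSU}, and unique continuation for nonlocal dispersive equations was studied in \cite{KPPV}. The triangular substitution is a form of backstepping \cite[Chapter 12]{Coron}. The weighted energy is Kato's \cite{Kato}, and it was combined with localized dissipation in \cite{LR}. The passage from quantitative rapid stabilization to finite-time extinction follows Coron and Nguyen \cite{CN} and Xiang \cite{Xiang}. Theorem~\ref{th:control}(2) uses Coron's return method \cite[Chapter 6]{Coron}, with a uniform drift as in \cite{Chap} and a moving control region as in \cite{RZ2}.

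Section~\ref{sec:prelim} fixes notation and the basic substitution. Section~\ref{sec:energy} contains the energy estimates and Section~\ref{sec:ucp} the unique continuation property. The key Lyapunov estimate is in Section~\ref{sec:lyap}, and Theorem~\ref{th:static} is proved in Section~\ref{sec:th1}. Section~\ref{sec:linear} gives linear stabilization with explicit constants. Theorems~\ref{th:main} and~\ref{th:control} are proved in Sections~\ref{sec:th2} and~\ref{sec:th3}. Appendix~\ref{appendix} contains a small-time version of Ingham's inequality.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
We write $(\cdot,\cdot)$ for the $L^2$ pairing, and set $\Lambda=(1-\p_x^2)^{1/2}$ and $\n{v}{\si}=\n{\Lambda^\si v}{L^2}$. Constants may depend on the equation, on $\om$ and on the Sobolev indices. Unless stated otherwise, $0<\al<2$, $s\geq4$, and
\[
L=D^\al\p_x,\qquad \cd=GD^\al G,\qquad \ell=s+2 .
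\]
The operator $G$ is symmetric, and its values have mean zero and support in $\om$.

Fix open intervals $\om_1\subset\om_2\subset\om$ and real smooth functions $\chi,\theta,\chi_1$ such that
\begin{gather*}
\chi\in C_c^\infty(\om),\quad \chi=1\text{ on }\om_2;\qquad
1-\theta\in C_c^\infty(\om_2),\quad \theta=0\text{ on }\om_1;\\
\chi_1\in C_c^\infty(\om_1),\quad \chi_1\not\equiv0 .
\end{gather*}
In particular $\theta$ and $\chi_1$ have disjoint supports.

\subsection{Functional space}
Choose a periodic $\rho$ with $\rho'=\epsilon(2\pi g-1)$ and $1\le\rho\le2$. If $\epsilon>0$ is small, then
\begin{equation}\label{eq:rho}
\rho g^2-\tfrac{1+\al}{2}\rho'\ \ge\ g^2-\tfrac{1+\al}2\epsilon(2\pi g-1)>0\quad\text{on }\bt .
\end{equation}
For integers $\si\ge2$, put
\[
E_\si(v)=\int_\bt\rho\,|\p_x^\si v|^2 .
\]
This is the square of an equivalent Hilbert norm on $H^\si_0$. We have $E_2(v)=(Qv,v)$, where $Qv=\p_x^2(\rho\,\p_x^2v)$.

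\subsection{Equation set-up}
Suppose that $f$ and $\phi$ have mean zero and support in $\om$, and that
\[
\p_tv+Lv+\p_xF(v)=f-L\phi .
\]
Then $u=v+\phi$ solves \eqref{eq:dg} with
\begin{equation}\label{eq:sub}
h=f+\p_t\phi+\p_x\big(F(v+\phi)-F(v)\big),
\end{equation}
which again has mean zero and support in $\om$. We will include $-\cd v$ in $f$, and so we study equations of the form
\begin{equation}\label{eq:v}
\p_tv+Lv+\cd v+\p_xF(v)=R .
\end{equation}

\section{Weighted energy estimates}\label{sec:energy}

\begin{lemma}\label{le:garding}
For each integer $\si\ge2$ there are $c_\si>0$ and a continuous nondecreasing function $\cn_\si\geq0$ such that, for smooth mean-zero $v$,
\[
\big(\rho\,\p_x^\si v,\ \p_x^\si(Lv+\cd v+\p_xF(v))\big)\ge c_\si\n{v}{\si+\al/2}^2-\cn_\si(\n{v}{2})\n{v}{\si}^2 .
\]
If $F=0$, then $\cn_\si$ can be taken constant.
\end{lemma}

\begin{proof}
Put $w=\p_x^\si v$. Since $L$ is skew-symmetric, $(\rho w,Lw)=\frac12([\rho,L]w,w)$. The commutator has principal symbol $-(1+\al)\rho'|\xi|^\al$. The operator $\cd$ equals $gD^\al g$ up to a smoothing operator. Thus the linear terms give a quadratic form in $w$ with principal symbol $(\rho g^2-\frac{1+\al}2\rho')|\xi|^\al$. By \eqref{eq:rho} and G\aa rding's inequality, it is at least $c\n{w}{\al/2}^2-C\n{w}{0}^2$.

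For the nonlinear term, write $\p_x^{\si+1}F(v)=F'(v)\p_xw+[\p_x^\si,F'(v)]\p_xv$. Integrate by parts in the first piece. By Moser's estimates, the $L^2$ norm of the second is at most $C(\n{v}{L^\infty})\n{\p_xv}{L^\infty}\n{v}{\si}$. Finally, $H^2\subset W^{1,\infty}$.
\end{proof}

Splitting frequencies at $|k|^\al\sim\mu$ gives, for $\mu\geq1$ and $\delta>0$,
\[
\mu\n{v}{\si}^2\le\delta\n{v}{\si+\al/2}^2+C_\delta\,\mu^{1+2\si/\al}\n{v}{0}^2 .
\]
Hence regular solutions of \eqref{eq:v} satisfy
\begin{equation}\label{eq:slave}
\frac d{dt}E_\si(v)+\mu E_\si(v)\le C\mu^{1+2\si/\al}\n{v}{0}^2+C\n{R}{\si}^2\qquad\text{for every }\mu\ge1 .
\end{equation}
Take $\mu=d/(t-t_0)$ with $d=1+2\si/\al$, multiply by $(t-t_0)^d$ and integrate. For $0<t-t_0\le1$ this gives the smoothing estimate
\begin{equation}\label{eq:smooth}
\n{v(t)}{\si}\le C(t-t_0)^{-\si/\al}\sup_{[t_0,t]}\n{v}{0}+C\sup_{[t_0,t]}\n{R}{\si}.
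\end{equation}
In both estimates, $C$ depends on the solution only through an upper bound for $\n{v}{2}$.

\begin{proposition}\label{pro:lwp}
Let $R=R(t,v)$ be continuous from $[t_0,t_1]\times H^2_0$ to $H^\ell_0$, and Lipschitz in $v$ on bounded sets, uniformly in $t$. For each $v(t_0)\in H^s_0$, equation \eqref{eq:v} has a unique maximal solution, continuous with values in $H^s_0$. It can be continued as long as $\n{v}{2}$ stays bounded, and it depends continuously on $v(t_0)$. For $2\le\si\le\ell$ it satisfies \eqref{eq:smooth} and the integrated form of \eqref{eq:slave}.
\end{proposition}

\begin{proof}
Add $\delta\p_x^4v$ to the left side of \eqref{eq:v}. The resulting semilinear parabolic problem is locally solvable. Since $(\rho w,\p_x^4w)\ge-C\n{w}{0}^2$, the estimates above are uniform in $\delta\in(0,1]$. They bound the solutions in $H^s$ on a time interval depending only on $\n{v(t_0)}{s}$, and in $H^\ell$ for $t>t_0$. By compactness we obtain a solution of \eqref{eq:v} with the same bounds. The continuation criterion follows from \eqref{eq:slave}.

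The difference $w$ of two solutions $v,v'$ satisfies
\[
\p_tw+Lw+\cd w+\p_x(\psi w)=R(t,v)-R(t,v'),
\]
where $\psi=\int_0^1F'(v'+rw)\,dr$ is bounded in $H^3$. Integration by parts gives $|(Qw,\p_x(\psi w))|\le C\n{\psi}{3}\n{w}{2}^2$. With Lemma~\ref{le:garding} for $F=0$, we get $\frac d{dt}E_2(w)\le CE_2(w)$. This proves uniqueness and Lipschitz dependence in $H^2$.

For $t>t_0$, continuity in $H^s$, both in time and in the data, follows by interpolation with \eqref{eq:smooth}. Suppose finally that $v^j(t_0)\to v(t_0)$ in $H^s$ and $t^j\to t_0$. Then $v^j(t^j)\rightharpoonup v(t_0)$, and $E_s(v^j(t^j))\le E_s(v^j(t_0))+C(t^j-t_0)$. So the convergence is strong.
\end{proof}

When $F=0$ and $R=0$, the same argument works in every $H^\si_0$, and $\frac{d}{dt}\n{v}{0}^2=-2\n{D^{\al/2}Gv}{0}^2$. Thus $W(t)=e^{-t(L+\cd)}$ is a contraction semigroup on $H^0_0$, and for all integers $\si\geq2$,
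\begin{equation}\label{eq:W}
\n{W(t)v_0}{\si}\le Ct^{-\si/\al}\n{v_0}{0},\qquad 0<t\le1 .
\end{equation}

\section{Unique continuation}\label{sec:ucp}

The next property involves no time variable. We give a proof which covers all our operators at once.

\begin{proposition}\label{pro:ucp}
Let $L=D^\al\p_x$ with $0<\al<2$, or $L=m(D)\p_x$ with $m$ as in \eqref{eq:wh}. If $\zeta$ is a mean-zero distribution on $\bt$, and both $\zeta$ and $L\zeta$ vanish on a nonempty open interval, then $\zeta=0$.
\end{proposition}

\begin{proof}
We may take the interval to be $(-\delta,\delta)$ and regard $\zeta$ as supported in $[\delta,2\pi-\delta]$. The function $Z(t)=\langle\zeta(y),e^{ty}\rangle$ is entire and $Z(0)=0$. By the Paley-Wiener-Schwartz theorem, for some $N$,
\[
|Z(-t)|+e^{-2\pi t}|Z(t)|\le C(1+t)^Ne^{-\delta t},\qquad t\ge0 .
\]
The resolvent $R_t=(t^2-\p_x^2)^{-1}$ has the periodic kernel
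\[
\frac{e^{-tz}+e^{-t(2\pi-z)}}{2t(1-e^{-2\pi t})},\qquad 0<z<2\pi .
\]
Therefore
\begin{equation}\label{eq:res}
\p_xR_t\zeta(x)=\frac{e^{tx}Z(-t)-e^{-tx}e^{-2\pi t}Z(t)}{2(1-e^{-2\pi t})},\qquad |x|<\delta .
\end{equation}

In the second case of the proposition, $L\zeta=\int_0^\infty\nu(t)\,\p_xR_t\zeta\,dt$. In the first case, there is $c>0$ such that
\[
D^\al\zeta=c\int_0^\infty t^{\al-1}(\zeta-t^2R_t\zeta)\,dt .
\]
So the same formula holds on $(-\delta,\delta)$, with $\nu(t)=-c\,t^{1+\al}$.

By \eqref{eq:res}, in both cases $L\zeta(x)=\int_\br e^{tx}q(t)\,dt$ for $|x|<\delta/2$, where $e^{\delta|t|/2}q\in L^1(\br)$ and
\[
q(t)=\frac{\nu(t)Z(-t)}{2(1-e^{-2\pi t})}\quad\text{for }t>0 .
\]
This integral is holomorphic in the strip $|\operatorname{Re}x|<\delta/2$ and vanishes for real $x$. Hence it vanishes on the imaginary axis, and $q=0$. So $Z$ vanishes on a set of positive measure, and $Z\equiv0$. Taking $t\in i\bz$ gives $\zeta=0$.
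\end{proof}

\begin{lemma}\label{le:dense}
For $L$ as in Proposition~\ref{pro:ucp}, the functions $f-L\phi$, with $f,\phi\in C_c^\infty(\om)$ of mean zero, are dense in every $H^\si_0$.
\end{lemma}

\begin{proof}
If a distribution $z$ annihilates them, then $z$ and $Lz$ are constant on $\om$. Proposition~\ref{pro:ucp}, applied to $\p_xz$, shows that $z$ is constant on $\bt$. Now use the Hahn-Banach theorem.
\end{proof}

\section{Lyapunov estimate}\label{sec:lyap}

For $v\in H^2_0$, put $\zeta=\p_xQv\in H^{-3}_0$, and define
\begin{align*}
a(v)&=\Lambda^{-\ell}(\chi\zeta), & Av&=\p_x\big(\chi\,\Lambda^{-\ell}a(v)\big),\\
b(v)&=\Lambda^{-\ell-3}\big(\chi_1L(\theta\zeta)\big), & Bv&=\p_x\big(\chi_1\Lambda^{-\ell-3}b(v)\big).
\end{align*}
The operator $A$ is bounded from $H^2_0$ to $H^\ell_0$. Since $\chi_1$ and $\theta$ have disjoint supports, $B$ maps distributions continuously to smooth functions. Moreover, $Bv$ is supported in $\supp\chi_1$ and depends only on the restriction of $v$ to an arbitrarily small neighborhood of $\supp\theta$.

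Integration by parts gives
\begin{equation}\label{eq:AB}
(Qv,Av)=-\n{a(v)}{0}^2,\qquad (Qv,-LBv)=-\n{b(v)}{0}^2-(b',b(v)),
\end{equation}
where $b'=\Lambda^{-\ell-3}(\chi_1L((1-\theta)\zeta))$. The order of $L$ is less than $3$, and $(1-\theta)\zeta=(1-\theta)\chi\zeta$. Thus there is $C_1\ge1$ with
\begin{equation}\label{eq:cross}
\n{b'}{0}^2\le C_1\n{a(v)}{0}^2 .
\end{equation}

\begin{lemma}\label{le:compact}
There are $C_0\ge1$ and a nondecreasing function $\ga_*$ such that, for all $\la>0$ and $v\in H_0^{2+\al/2}$,
\begin{equation}\label{eq:ehr}
\la\n{v}{2}^2\le c_2\n{v}{2+\al/2}^2+\tfrac12\ga_*(\la)\big(\n{a(v)}{0}^2+\n{b(v)}{0}^2\big).
\end{equation}
If $\n{v}{2}\ge C_0\n{\theta v}{2}$, then \eqref{eq:ehr} holds without the term $\n{b(v)}{0}^2$.
\end{lemma}

\begin{proof}
Suppose that for some $\la$ no constant works in \eqref{eq:ehr}. Then there is a sequence with $\n{v_j}{2}=1$, bounded in $H^{2+\al/2}$, along which $a(v_j)$ and $b(v_j)$ tend to zero. A subsequence converges in $H^2$ to some $v\ne0$ with $a(v)=b(v)=0$. Thus $\zeta=0$ on $\om_2$, so $\theta\zeta=\zeta$, and then $\chi_1L\zeta=0$. Proposition~\ref{pro:ucp} gives $\zeta=0$. Hence $Qv$ is constant and $E_2(v)=(Qv,v)=0$, a contradiction.

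For the second assertion, we first show that $a(v)=0$ implies $\n{v}{2}\le C\n{\theta v}{2}$. Fix $g_0\in C_c^\infty(\om_2)$ with integral one, and put $w=\theta v-(\int\theta v)g_0$. The function $v-w$ has mean zero and compact support in $\om_2$, where $Qv$ is constant. So
\[
E_2(v)=(Qv,w)\le C\n{v}{2}\n{\theta v}{2},
\]
as claimed. Choose $C_0$ strictly larger than the constant in the claimed inequality. The cone $\{\n{v}{2}\ge C_0\n{\theta v}{2}\}$ is closed in $H^2_0$ and contains no nonzero $v$ with $a(v)=0$. The same compactness argument now applies within this cone.
\end{proof}

We now choose the gains. Write $\cn=\cn_2$, fix $C_2\ge1$ with $\n{\theta v}{2}^2\le C_2\n{v}{2}^2$, and let $r_0=2C_0\sqrt{C_2}$. Take a smooth nondecreasing function $\Gamma$ on $[0,\infty)$ with
\begin{equation}\label{eq:Gamma}
\Gamma=0\text{ on }[0,C_2],\qquad \Gamma(r^2/C_0^2)\ge\ga_*(\cn(r)+r)\quad\text{for }r\ge r_0 .
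\end{equation}
Given a smooth function $\ga(t)\ge0$, constant or periodic, set
\begin{equation}\label{eq:fphi}
\begin{aligned}
f(t,v)&=\ga_1Av, &\ga_1&=C_1\big(\ga(t)+\Gamma(C_2\n{v}{2}^2)\big),\\
\phi(t,v)&=\ga_2Bv, &\ga_2&=\ga(t)+\Gamma(\n{\theta v}{2}^2).
\end{aligned}
\end{equation}
Note that $\ga_1\ge C_1\ga_2$. Both $f$ and $\phi$ vanish when $\ga(t)=0$ and $\n{v}{2}\le1$. Our closed loop, in the unknown $v$, is
\begin{equation}\label{eq:loop}
\p_tv=V(t,v):=-Lv-\cd v-\p_xF(v)+f(t,v)-L\phi(t,v)+p(t,v).
\end{equation}
Here $p$ is an additional continuous force with values in $H^\ell_0$, supported in $\om$. It is needed only for Theorem~\ref{th:main}.

\begin{proposition}\label{pro:lyap}
Let $v$ be a solution of \eqref{eq:loop}, continuous in $H^s_0$. Put $r=\n{v}{2}$ and $I=\frac12\frac d{dt}E_2(v)-(Qv,p)$. Then:
\begin{enumerate}
\item $I\le-r^3$ whenever $r\ge r_0$;
\item $I\le\cn(r_0)r^2$ at all times;
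\item for each $\la>0$ there is $\ga_\la$ such that $I\le-\la r^2$ whenever $\ga(t)\ge\ga_\la$.
\end{enumerate}
The constants do not depend on the functions $\ga$ and $p$.
\end{proposition}

\begin{proof}
The computation is legitimate because $v$ is continuous in $H^4$ and $\p_tv$ is continuous in $H^1$. By \eqref{eq:cross},
\[
\ga_2|(b',b)|\le\tfrac12\ga_2\n{b}{0}^2+\tfrac12\ga_1\n{a}{0}^2 .
\]
Lemma~\ref{le:garding} and \eqref{eq:AB} then give
\begin{equation}\label{eq:I}
I\le\cn(r)r^2-c_2\n{v}{2+\al/2}^2-\tfrac12\ga_1\n{a}{0}^2-\tfrac12\ga_2\n{b}{0}^2 .
\end{equation}
Suppose that $\ga(t)+\Gamma(r^2/C_0^2)\ge\ga_*(\mu)$ for some $\mu>0$. Then $\ga_1\ge\ga_*(\mu)$. If $r\le C_0\n{\theta v}{2}$, then also $\ga_2\ge\ga_*(\mu)$, and we use \eqref{eq:ehr}. Otherwise we use the second assertion of Lemma~\ref{le:compact}. In both cases,
\[
I\le(\cn(r)-\mu)r^2 .
\]
With $\mu=\cn(r)+r$ and \eqref{eq:Gamma}, this proves (1). Assertion (2) follows from (1) and \eqref{eq:I}.

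For (3), let $r_1=\max(r_0,\la)$ and $\ga_\la=\ga_*(\cn(r_1)+\la)$. Use (1) when $r\ge r_1$, and take $\mu=\cn(r_1)+\la$ when $r\le r_1$.
\end{proof}

If $p=0$ on $[t_0,t]$, then (1) gives $\frac d{dt}E_2\le-cE_2^{3/2}$ whenever $E_2\ge2r_0^2$. Hence
\begin{equation}\label{eq:univ}
\n{v(t)}{2}\le C\big(1+(t-t_0)^{-1}\big),
\end{equation}
with $C$ independent of the initial data and of $\ga$.

\section{Proof of Theorem~\ref{th:static}}\label{sec:th1}

We first show that \eqref{eq:loop} is equation \eqref{eq:dg} with a state feedback, written in other coordinates.

\begin{lemma}\label{le:conj}
For each $t$, the map $v\mapsto u=v+\phi(t,v)$ is a smooth diffeomorphism of $H^s_0$, with inverse $u\mapsto u-\phi(t,u)$. Both maps fix the origin and are Lipschitz on bounded sets, uniformly in $t$. With $v=u-\phi(t,u)$, define
\begin{equation}\label{eq:h}
h(t,u)=f+p-\cd v+\p_t\phi+d_v\phi[V]+\p_x\big(F(u)-F(v)\big),
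\end{equation}
where $f,p,V$ and the partial derivatives of $\phi$ are evaluated at $(t,v)$. Then $h$ is continuous from $\br\times H^s_0$ to $H^{s-2}_0$ and is supported in $\om$. A function $u$, continuous in $H^s_0$, solves \eqref{eq:dg} with this feedback if and only if $v$ solves \eqref{eq:loop}.
\end{lemma}

\begin{proof}
The function $\phi(t,v)$ is supported in $\supp\chi_1$. It does not change if $v$ is modified by a function with support in that set. Therefore
\[
\phi\big(t,v\pm\phi(t,v)\big)=\phi(t,v),
\]
which gives the inverse. The Lipschitz bounds are clear from \eqref{eq:fphi}.

Next,
\[
d_v\phi[V]=\ga_2BV+2\Gamma'(\n{\theta v}{2}^2)\,(\Lambda^4(\theta v),\theta V)\,Bv .
\]
This is well defined and continuous for $v\in H^4$ and $V\in H^1$. So $h$ has the stated continuity, mean and support.

By \eqref{eq:h}, the closed-loop equation \eqref{eq:dg} reads
\[
\p_tu=V+\p_t\phi+d_v\phi[V].
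\]
If $v$ solves \eqref{eq:loop}, this is the chain rule, as in \eqref{eq:sub}. Conversely, if $u$ solves this equation, then $u=v$ and $\p_tu=V$ near $\supp\theta$. Hence $\frac d{dt}\phi(t,u(t))=\p_t\phi+d_v\phi[V]$, and $\p_tv=V$.
\end{proof}

To prove Theorem~\ref{th:static}, take $p=0$ and $\ga\equiv\ga_{2\la}$. The feedback \eqref{eq:h} is then independent of time, smooth, and zero at the origin. Since $E_2(v)\le2\n{v}{2}^2$, Proposition~\ref{pro:lyap}(3) gives
\begin{equation}\label{eq:H2}
\n{v(t)}{2}\le Ce^{-\la(t-t')}\n{v(t')}{2},\qquad t\ge t'\ge0 .
\end{equation}
Global well-posedness follows from Proposition~\ref{pro:lwp} and Lemma~\ref{le:conj}.

On bounded subsets of $H^2_0$ we have $\n{f-L\phi}{s}+\n{\phi}{s}\le C\n{v}{2}$. Integrating \eqref{eq:slave} with $\si=s$ and $\mu=2\la+1$, and using \eqref{eq:H2}, we obtain \eqref{eq:dec1}.

By \eqref{eq:univ} and \eqref{eq:H2}, $\n{v(t)}{2}\le Ce^{-\la t}$ for $t\ge\frac12$, with $C$ independent of the data. Applying \eqref{eq:smooth} on $[t-\frac12,t]$ gives $\n{u(t)}{s}\le Ce^{-\la t}$ for $t\ge1$. Together with \eqref{eq:dec1} for $\n{u_0}{s}\le1$, this proves \eqref{eq:dec2}. \qed

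\section{Linear stabilization}\label{sec:linear}

The gains above come from a compactness argument. To reach zero in finite time we also need, for small states only, feedbacks whose cost is subexponential in the decay rate. Put
\[
\kappa=\frac2{2+\al}<1 .
\]

\begin{proposition}\label{pro:rapid}
For every $\la\ge1$ there is a bounded operator $K_\la:H^0_0\to H^\ell_0$, with values supported in $\om$, such that
\[
\n{K_\la}{H^0_0\to H^\ell_0}\le e^{C\la^\kappa},\qquad
\n{e^{t(-L-\cd+K_\la)}}{H^0_0\to H^0_0}\le e^{C\la^\kappa}e^{-\la t}\quad(t\ge0).
\]
The constant $C$ does not depend on $\la$.
\end{proposition}

\begin{proof}
Let $\cb=G\Lambda^{-\ell}$, and consider
\begin{equation}\label{eq:lin}
\p_ty+Ly+\cd y=\cb w,\qquad y(0)=y_0\in H^0_0 .
\end{equation}
We first steer $y_0$ to zero in time $2\tau$, for any $0<\tau\le1$. On $[0,\tau]$ take $w=0$. By \eqref{eq:W}, $y_1=y(\tau)$ satisfies $\n{y_1}{\ell+3}\le C\tau^{-(\ell+3)/\al}\n{y_0}{0}$.

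Shift the second interval to $[0,\tau]$, and write $y_1=\sum_{k\ne0}c_ke^{ikx}$. With $q_k$ from Lemma~\ref{le:bi} in Appendix~\ref{appendix}, put
\[
w_1(t,x)=-2\pi\operatorname{Re}\sum_{k\ne0}c_k\,q_k(t)\,\frac{Ge^{ikx}}{\n{Ge^{ikx}}{0}^2}.
\]
The denominators are bounded below, since none is zero and they tend to $\n{g}{0}^2$. By Duhamel's formula for each Fourier coefficient, the solution of $\p_ty+Ly=Gw_1$ with data $y_1$ vanishes at time $\tau$. Moreover,
\[
\n{w_1}{L^2_tH^{\ell+2}}+\n{y}{L^\infty_tH^{\ell+2}}\le e^{C\tau^{-2/\al}}\n{y_1}{\ell+3}.
\]
This $y$ solves the equation in \eqref{eq:lin} with $w=\Lambda^\ell(w_1+D^\al Gy)$.

Return to the original time variable, take $w=0$ after time $2\tau$, and choose $\tau=\la^{-\al/(2+\al)}$. We have found a control with
\begin{equation}\label{eq:cost}
\int_0^\infty e^{2\la t}\big(\n{y}{0}^2+\n{w}{0}^2\big)\,dt\le e^{4\la\tau+C\tau^{-2/\al}}\n{y_0}{0}^2\le e^{C\la^\kappa}\n{y_0}{0}^2 .
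\end{equation}

We now use the linear-quadratic regulator theorem \cite[Section 6.2]{CZ}. It concerns $z'=\mathcal Az+\cb w$, where $\mathcal A$ generates a $C^0$ semigroup on a Hilbert space and $\cb$ is bounded. Suppose that for every $z_0$ some control makes $\int_0^\infty(\|z\|^2+\|w\|^2)\,dt$ finite. Then the minimal cost is $(Pz_0,z_0)$ for a bounded self-adjoint $P\ge0$, and it is attained by $w=-\cb^*Pz$.

Apply this with $\mathcal A=\la-L-\cd$ and $z=e^{\la t}y$. By \eqref{eq:cost}, $\|P\|\le e^{C\la^\kappa}$. Set $K_\la=-\cb\cb^*P$. Since $-L-\cd$ is dissipative, the optimal trajectory satisfies
\[
\n{z(t)}{0}^2\le\n{z_0}{0}^2+\int_0^\infty\big(2\la\n{z}{0}^2+C\n{z}{0}\n{w}{0}\big)\,dt\le e^{C\la^\kappa}\n{z_0}{0}^2 .
\]
This is the required semigroup bound.
\end{proof}

\begin{lemma}\label{le:step}
There is $C_*>0$ with the following property. Let $\la\ge1$ and $M=e^{C_*\la^\kappa}$, and let $t_0<t_1$. There is a norm-continuous family $K(t):H^0_0\to H^\ell_0$, with values supported in $\om$, such that $\|K(t)\|\le M$ and $K(t_0)=K(t_1)=0$. Any solution of \eqref{eq:v} with $R=K(t)v$ satisfies, for $t_0\le t\le t_1$,
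\[
\n{v(t)}{s}\le Me^{-\la(t-t_0)/2}\n{v(t_0)}{s},
\]
provided that $\n{v}{2}\le M^{-1}$ on $[t_0,t]$.
\end{lemma}

\begin{proof}
Let $N=e^{C\la^\kappa}$ be the bound in Proposition~\ref{pro:rapid}. Take $K(t)=\eta(t)K_\la$. Here $\eta$ is continuous, $0\le\eta\le1$, $\eta(t_0)=\eta(t_1)=0$, and $\eta=1$ outside two end intervals of length at most $(N+\la)^{-1}$. On these intervals the linear flow grows at a rate at most $N$. So the propagator of $-L-\cd+K(t)$ from $t'$ to $t$ has norm at most $e^2Ne^{-\la(t-t')}$ on $H^0_0$.

Since $F'(0)=0$, we have
\[
\n{\p_xF(v)}{0}\le C\n{v}{2}\n{v}{0}\le CM^{-1}\n{v}{0}.
\]
For large $C_*$, Duhamel's formula and Gronwall's inequality give
\[
\n{v(t)}{0}\le e^2Ne^{-\la(t-t_0)/2}\n{v(t_0)}{0}.
\]
Insert this in \eqref{eq:slave} with $\si=s$ and $\mu=2\la$, and use $\n{R}{s}\le N\n{v}{0}$. The claimed estimate follows, with a constant which is polynomial in $N$ and $\la$. That constant is at most $M$ if $C_*$ is large.
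\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:th2}

Replacing $T$ by $T/j$ for an integer $j$, we may assume that $T\le1$. By Lemma~\ref{le:conj}, it suffices to choose $T$-periodic $\ga$ and $p$, with $p(t,0)=0$, for which \eqref{eq:loop} has properties (1)--(3).

\subsection*{The force $p$}
Let $t_0^*=T/2$ and $t_{n+1}^*=t_n^*+\tau_n$, where $\tau_n=\tau_02^{-n(1-\kappa)/2}$ and $\sum_n\tau_n=T/2$. Put
\[
\la_n=2^n\la_0,\qquad M_n=e^{C_*\la_n^\kappa}.
\]
Fix $\la_0\ge1$ so large that $\la_0^{1-\kappa}\tau_0\ge12C_*$. Then
\begin{equation}\label{eq:sched}
e^{-\la_n\tau_n/2}\le M_{n+1}^{-3}\qquad\text{for all }n\ge0 .
\end{equation}
Let $K_n(t)$ be given by Lemma~\ref{le:step} for $\la_n$ and the interval $[t_n^*,t_{n+1}^*]$. Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $p=0$ on $[0,T/2]$ and
\[
p(t,v)=\vartheta\big(M_n^2\n{v}{0}\big)\,K_n(t)v,\qquad t_n^*\le t\le t_{n+1}^* .
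\]
On this interval,
\begin{equation}\label{eq:p}
\n{p(t,v)}{\ell}\le\min\big(M_n\n{v}{0},\ 2M_n^{-1}\big).
\end{equation}
So $p\to0$ uniformly in $v$ as $t\uparrow T$, and its periodic extension is continuous and bounded. It is Lipschitz in $v$, locally uniformly for $t\in[0,T)$.

\subsection*{The gain $\ga$}
For a number $\la$ to be fixed below, let $\ga\ge0$ be smooth and $T$-periodic, equal to $\ga_\la$ on $[T/8,T/4]$ and to $0$ on $[3T/8,T]$.

\subsection*{Well-posedness}
Since $p$ is bounded, Proposition~\ref{pro:lyap}(1) bounds $\n{v}{2}$ for all later times, uniformly for bounded data. By Proposition~\ref{pro:lwp}, a solution starting at $t_0\in[0,T)$ exists on $[t_0,T)$, is unique, and depends continuously on the data.

Near $t=T$, estimate \eqref{eq:smooth} bounds $v$ in $H^\ell$, and the equation bounds $\p_tv$ in $H^{\ell-3}$. So solutions with bounded data are uniformly equicontinuous in $H^s$ near $T$. They therefore extend to $t=T$, with continuous dependence. Restarting at each multiple of $T$ proves (1).

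\subsection*{Extinction}
Take any solution defined on $[0,T]$. In this paragraph, $C_T$ does not depend on the solution or on $\la$. By \eqref{eq:univ}, $\n{v(T/8)}{2}\le C_T$. Use Proposition~\ref{pro:lyap}(3) on $[T/8,T/4]$, and then Proposition~\ref{pro:lyap}(2). This gives
\[
\n{v(t)}{2}\le C_Te^{-\la T/16}\qquad\text{for }T/4\le t\le T/2 .
\]
For large $\la$ the right side is at most $1$, so $f=\phi=p=0$ on $[3T/8,T/2]$. Then \eqref{eq:smooth} yields $\n{v(T/2)}{s}\le C_Te^{-\la T/16}$. Fix $\la$ so large that this is at most $\frac12M_0^{-3}$.

\begin{claim}
For all $n\ge0$, we have $\n{v(t_n^*)}{s}\le\frac12M_n^{-3}$, and $\n{v}{s}\le\frac12M_n^{-2}$ on $[t_n^*,t_{n+1}^*]$.
\end{claim}

\begin{proof}
The first bound holds for $n=0$. Assume that it holds for $n$. As long as $\n{v}{s}\le M_n^{-2}$, we have $f=\phi=0$ and $p=K_n(t)v$. Lemma~\ref{le:step} then gives
\[
\n{v(t)}{s}\le\tfrac12M_n^{-2}e^{-\la_n(t-t_n^*)/2}.
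\]
By continuity, this holds on the whole interval. By \eqref{eq:sched}, the first bound follows for $n+1$.
\end{proof}

Thus $v(T)=0$, and the solution stays at zero by uniqueness. Every interval $[t_0,t_0+2T]$ contains a full period $[jT,(j+1)T]$. This proves (2).

\subsection*{Stability}
As long as $\n{v}{s}\le1$, estimate \eqref{eq:slave} gives
\[
\frac d{dt}E_s(v)\le CE_s(v)+C\n{p}{s}^2 .
\]
Let $0<\ve<1$ and $t_0\in[0,T]$. By \eqref{eq:p}, we have $\n{p}{s}\le M_n\n{v}{s}$ before time $t_n^*$, and $\n{p}{s}\le2M_n^{-1}$ on $[t_n^*,T]$. Apply Gronwall's inequality separately on the two intervals. We get
\[
\n{v(t)}{s}\le C_n\n{v(t_0)}{s}+CM_n^{-1},\qquad t_0\le t\le T,
\]
as long as $\n{v}{s}\le1$, with $C$ independent of $n$. Choose first $n$ large and then $\delta$ small. Data of norm at most $\delta$ then stay of norm at most $\ve$ until the end of the current period. Applying this twice covers the next full period, after which the solution is zero. This proves (3). \qed

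\section{Proof of Theorem~\ref{th:control}}\label{sec:th3}

Both equations are invariant under
\[
(u,h)(t,x)\mapsto(u,-h)(T-t,-x),
\]
which replaces $\om$ by $-\om$. It therefore suffices to steer an arbitrary $u_0$ to zero in time at most $T/2$, with a force that vanishes at the final time. Part (1) follows from Theorem~\ref{th:main} with period $T/4$.

For part (2), let $L=m(D)\p_x$ and $s\geq2$. We have $|(\xi m(\xi))'|\le m(1)$ for $|\xi|\ge1$. So the symbol of $L$ is Lipschitz on $\bz$, and the commutator of $L$ with a smooth function is bounded on every $H^\si$.

Fix $0<\tau\le T/2$ and $c\in C_c^\infty(0,\tau)$ with $c\ge0$ and $\int_0^\tau c=2\pi$. We first treat an equation with the additional drift $c(t)$.

\begin{lemma}\label{le:drift}
There is $\tau_*>0$, depending on $\n{u_0}{s}$ but not on $c$, with the following property. Let $\tau\le\tau_*$, and let $e\in C([0,\tau];H^s_0)$ satisfy $\n{e}{L^1_tH^s}\le1$. Then there are $w,f\in C([0,\tau];H^s_0)$, with $f$ compactly supported in $(0,\tau)\times\om$, such that
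\[
\p_tw+c(t)\p_xw+Lw+w\p_xw=f+e,\qquad w(0)=u_0,\quad w(\tau)=0 .
\]
\end{lemma}

\begin{proof}
Let $X(t)=\int_0^tc$, and pass to the frame $z(t,x)=w(t,x+X(t))$. This removes the drift. We keep the names $f,e$ for the translated forces. With $g$ from \eqref{eq:G}, define on mean-zero functions
\[
\cm_tz=\p_x\big(g(x+X(t))\,\p_x^{-1}z\big).
\]
Back in the original frame, $\cm_tz$ is supported in $\supp g$. Since $X$ increases from $0$ to $2\pi$,
\begin{equation}\label{eq:sweep}
\int_0^\tau c(t)\,\cm_t\,dt=\mathrm{Id}.
\end{equation}

Let $\mathcal Z$ be the set of $\bar z\in C([0,\tau];H^{s-1}_0)$ with $\n{\bar z(t)}{s}\le r$ for all $t$, where $r\geq1$ is fixed below. It is complete for the $C([0,\tau];H^{s-1})$ distance. For $\bar z\in\mathcal Z$, put $\mathcal L(t)=L+\Pi\,\bar z(t)\p_x$, where $\Pi$ removes the mean. Let $S(t,t')$ be the propagator of $\p_tz+\mathcal L(t)z=0$. By the standard transport estimates, it is strongly continuous on $H^s_0$ and on $H^{s-1}_0$, with norm at most $e^{Cr\tau}$.

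We have $\cm_t=g_t+g_t'\,\p_x^{-1}$, where $g_t=g(\cdot+X(t))$. Hence $[\mathcal L(t'),\cm_t]$ has norm at most $Cr$ on both spaces. Moreover,
\[
S(0,t)\cm_tS(t,0)=\cm_t+\int_0^tS(0,t')\,[\mathcal L(t'),\cm_t]\,S(t',0)\,dt' .
\]
By \eqref{eq:sweep}, if $r\tau$ is small, then
\[
\mathcal G=\int_0^\tau c(t)\,S(0,t)\cm_tS(t,0)\,dt
\]
is within distance $\frac12$ of the identity on both spaces. Define
\begin{gather*}
y=-\mathcal G^{-1}\Big(u_0+\int_0^\tau S(0,t)e(t)\,dt\Big),\qquad f(t)=c(t)\,\cm_tS(t,0)y,\\
z(t)=S(t,0)\Big(u_0+\int_0^tS(0,t')(f+e)(t')\,dt'\Big).
\end{gather*}
Then $z(0)=u_0$ and $z(\tau)=0$. Also $\n{z(t)}{s}\le C_3(1+\n{u_0}{s})$, where $C_3\geq1$ does not depend on $r$, $\tau$ or $c$. Choose $r=C_3(1+\n{u_0}{s})$, so that $\bar z\mapsto z$ maps $\mathcal Z$ to itself.

For two elements $\bar z,\bar z'$ of $\mathcal Z$, Duhamel's formula and the algebra property of $H^{s-1}$ give
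\[
\n{S(t,t')-S'(t,t')}{H^s_0\to H^{s-1}_0}\le C\tau\sup_t\n{\bar z-\bar z'}{s-1}.
\]
The same bound follows for the differences of $\mathcal G$ and of $\mathcal G^{-1}$. Substituting in the formulas above,
\[
\sup_t\n{z-z'}{s-1}\le Cr\tau\sup_t\n{\bar z-\bar z'}{s-1}.
\]
So the map is a contraction for small $\tau$. At its fixed point $\Pi(z\p_xz)=z\p_xz$, which proves the lemma.
\end{proof}

It remains to create the drift from $\om$. Fix $\tau\le\min(\tau_*,T/2)$ and then $c$. The function $U=1-2\pi g$ has mean zero and equals $1$ outside $\om$. Put
\[
\Psi=c'(t)\,U+c(t)\,LU+c(t)^2\,U\p_xU .
\]
Apply Lemma~\ref{le:dense} to each of the three spatial profiles. This gives $f_0,\phi\in C_c^\infty((0,\tau)\times\om)$, of mean zero at each time, such that
\[
e=f_0-L\phi-\Psi\quad\text{satisfies}\quad\n{e}{L^1_tH^s}\le1 .
\]
Take $w$ and $f$ from Lemma~\ref{le:drift}, and set $u=cU+w+\phi$. Then $u(0)=u_0$ and $u(\tau)=0$. A direct computation gives
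\[
\p_tu+Lu+u\p_xu=f+f_0+\p_t\phi+\p_x\Big(c(U-1)w+\phi(cU+w)+\tfrac12\phi^2\Big).
\]
The right side belongs to $C([0,\tau];H^{s-1}_0)$ and is compactly supported in $(0,\tau)\times\om$. This completes the proof. \qed

\appendix
\section{Ingham's inequality in small time}\label{appendix}

Ingham's inequality \cite{Ing} states the following. If real numbers $\mu_j$ are at mutual distance at least $d$, and $J$ is an interval with $|J|\ge4\pi/d$, then
\[
|J|\sum_j|a_j|^2\le C\int_J\Big|\sum_ja_je^{i\mu_jt}\Big|^2dt,
\]
with an absolute constant $C$. We remove the low frequencies by Haraux's averaging argument \cite{Har} and keep track of the constants. Write $L_k=k|k|^\al$.

\begin{lemma}\label{le:bi}
For $0<\tau\le1$ and $k\ne0$, there is $q_k\in L^2(0,\tau)$ such that
\[
\int_0^\tau q_k(t)e^{iL_jt}\,dt=\delta_{jk}\quad(j\ne0),\qquad \n{q_k}{L^2}\le e^{C\tau^{-2/\al}},
\]
where $C$ depends only on $\al$.
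\end{lemma}

\begin{proof}
Let $N=\lceil(8\pi/\tau)^{1/\al}\rceil$ and $\epsilon=\tau/(8N)$. For a finite sum $y(t)=\sum_{n\ne0}a_ne^{iL_nt}$, define
\[
T_jy(t)=y(t)-\frac1{2\epsilon}\int_{-\epsilon}^{\epsilon}e^{-iL_jr}y(t+r)\,dr .
\]
This operator multiplies $a_n$ by
\[
1-\frac{\sin(\epsilon(L_n-L_j))}{\epsilon(L_n-L_j)} .
\]
The factor is zero for $n=j$. It is at least $c\epsilon^2$ for $n\neq j$, with $0<c\le1$, because $|L_n-L_j|\ge1$.

Apply all the $T_j$ with $0<|j|\le N$ and $j\ne k$, and call the result $\tilde y$. On $J=[\tau/4,3\tau/4]$ we have $\n{\tilde y}{L^2(J)}\le2^{2N}\n{y}{L^2(0,\tau)}$. The frequencies of $\tilde y$ are $L_k$ and the $L_n$ with $|n|>N$. They are at mutual distance at least $N^\al\ge4\pi/|J|$. Ingham's inequality gives
\[
|a_k|\le C\tau^{-1/2}\Big(\frac{2}{c\epsilon^2}\Big)^{2N}\n{y}{L^2(0,\tau)}\le e^{C\tau^{-2/\al}}\n{y}{L^2(0,\tau)} .
\]
The Riesz representation theorem now provides $q_k$.
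\end{proof}

\end{document}
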